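\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Sums of two integers with prescribed numbers of prime divisors]{The binary Goldbach problem for integers with a prescribed number of prime divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that, for any $k$ and $\ell$ exceeding an absolute constant, every large integer is the sum of a product of exactly $k$ distinct primes and an integer with exactly $\ell$ distinct prime divisors. By the same method, we find an integer $t$ such that every large integer is the sum of two integers each having exactly $t$ divisors.
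\end{abstract}

\maketitle

\section{Introduction}

Goldbach's conjecture asserts that every even integer $N\geq 4$ is a sum of two primes, and much of sieve theory grew out of attempts to approximate it. Brun \cite{Br} showed that every large even integer is a sum of two integers with at most nine prime factors each. The strongest result of this type is due to Chen \cite{Ch}, who proved that one summand may be taken to be prime and the other to have at most two prime factors. Such theorems bound the number of prime factors of the summands, but they do not determine it, and this reflects the parity problem of sieve theory.

Write $\omega(n)$ for the number of distinct prime divisors of $n$, and $d(n)$ for the number of its divisors. It is natural to ask whether there are fixed integers $k$ and $\ell$ such that
\begin{equation}\label{problem}
N=a+b,\qquad \omega(a)=k,\qquad \omega(b)=\ell
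\end{equation}
is soluble in positive integers for \emph{every} large $N$. As far as we know, this has not been established for any pair $(k,\ell)$. Even questions about the parity of the number of prime factors of $a$ and $b$, with no bound on that number, are delicate. For instance, it is a recent theorem of Mangerel \cite{Ma} that $\lambda(a)\lambda(N-a)$ takes both signs when $N$ is large, where $\lambda$ is the Liouville function.

Much more is known for the equation $a-b=h$ with $h$ fixed. Answering a question of Erd\H{o}s and Mirsky \cite{EM}, Heath-Brown \cite{HB} proved that $d(n)=d(n+1)$ infinitely often. Pinner \cite{Pi} extended this to every fixed shift, and Schlage-Puchta \cite{SP} treated the equation $\omega(n)=\omega(n+1)$. Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY2} were able to prescribe the common value, and Eberhard \cite{Eb} showed that $d(n+1)/d(n)$ takes every positive rational value. Another approach, through correlations of multiplicative functions, has been developed in \cite{TT, Guo, OAI}. All of these works concern shifts that are fixed, or are small compared with the variables.

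In this paper we solve \eqref{problem} for all $k$ and $\ell$ beyond an absolute constant.

\begin{theorem}\label{thm:uniform}
There are effectively computable absolute constants $K_0,N_0,C,c>0$ with the following property. If $N\geq N_0$, and $k,\ell$ are integers with
\[
K_0\leq k,\ell\leq \frac{c\log N}{\log\log N},
\]
then \eqref{problem} has at least $N(\log N)^{-C(k+\ell)}$ solutions in coprime cube-free positive integers $a,b$.
\end{theorem}

Since $\omega(n)\ll\log N/\log\log N$ for $n\leq N$, the range of $k$ and $\ell$ is best possible apart from the values of $K_0$ and $c$.

When $k$ and $\ell$ are fixed, we can specify the shape of the factorization of one summand completely. The \emph{exponent pattern} of $p_1^{k_1}\cdots p_n^{k_n}$, where the $p_i$ are distinct primes and the $k_i$ are positive, is the multiset $\{k_1,\ldots,k_n\}$.

\begin{theorem}\label{thm:pattern}
There is an absolute constant $K_1\in\mathbb N$ such that the following holds. Let $\mathbf{k}$ be an exponent pattern in which $1$ occurs at least $K_0$ times, let $\ell\geq K_0$, and let $t$ be a positive multiple of $K_1$. Then every sufficiently large integer $N$ can be written
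\begin{enumerate}
\item as $a+b$, where $a$ has exponent pattern $\mathbf k$ and $\omega(b)=\ell$;
\item as $a+b$, where $a$ has exponent pattern $\mathbf k$ and $d(b)=t$.
\end{enumerate}
In each case there are at least $N(\log N)^{-C'}$ such representations with $a,b$ positive and coprime, where $C'$ depends only on $\mathbf k$, $\ell$ and $t$.
\end{theorem}

In particular, the summand $a$ in \eqref{problem} may be taken to be square-free. From Theorem \ref{thm:pattern} we also deduce a Goldbach analogue of the theorems of Heath-Brown and Eberhard.

\begin{corollary}\label{cor:divisors}
Let $t_1$ and $t_2$ be positive multiples of $K_1$. Every sufficiently large integer is a sum of coprime positive integers $a,b$ with $d(a)=t_1$ and $d(b)=t_2$. In particular, the integers with exactly $K_1$ divisors form an asymptotic basis of order two. Moreover, for each positive rational $\xi$, every sufficiently large integer is of the form $a+b$ with $d(a)/d(b)=\xi$.
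\end{corollary}

Like Heath-Brown \cite{HB}, we sieve many linear forms at once, with the forms arranged so that pairs of them give solutions to our equation. In his argument \emph{every} pair of forms gives a solution. The sieve makes the number of prime factors of each form small compared with the number of forms, and the pigeonhole principle supplies two forms with equally many prime factors.

Our problem presents two further difficulties. The first is that a representation $N=a+b$ can only come from an increasing form and a decreasing form. The graph of usable pairs is therefore bipartite, and the pigeonhole principle says nothing about it. We instead construct forms $L_1,\ldots,L_m$ and $L'_1,\ldots,L'_m$ satisfying
\[
\frac{A_i}{D_{ij}}L_i(x)+\frac{B_j}{D_{ij}}L'_j(x)=N\qquad(1\leq i,j\leq m),
\]
where the $D_{ij}$ are square-free and pairwise coprime. Division of $B_j$ by a prime $p\mid D_{ij}$ lowers $\omega(B_j)$ if $p\,\|\,B_j$, and leaves it unchanged if $p^2\mid B_j$. As $p$ belongs to just one pair $(i,j)$, each pair can be tuned independently to its own guess for the values of $\omega(L_i(x))$ and $\omega(L'_j(x))$. There are $m^2$ guesses, but only $2m$ unknown values, most of which are at most a power of $\log m$. A random choice of the guesses then ensures that one of them is right, whatever these values are.

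The second difficulty is that a prime dividing $N$ cannot separate $a$ from $b$. The integers $D_{ij}$ must therefore vary with $N$, while their numbers of prime factors remain bounded. We obtain them from a preliminary application of the sieve.

We do not obtain the expected order of magnitude for the number of representations, and the constants $K_0$ and $K_1$ given by our proof are very large. Nor can we prescribe the number of prime factors of both summands \emph{counted with multiplicity}. If $\chi$ is an odd real character modulo $N$, then $\chi(a)\chi(N-a)=-1$ whenever $(a,N)=1$, so that problem appears to require an input which distinguishes $\lambda$ from such a character.

Section \ref{sec:lemmas} contains the standard estimates that we quote, the combinatorial lemma, and the statement of Proposition \ref{mainprop}, which provides the linear forms. In Section \ref{sec:sieve} we study the number of prime factors of linear forms on a sifted set, and in Section \ref{sec:prop} we prove Proposition \ref{mainprop}. Theorem \ref{thm:uniform}, Theorem \ref{thm:pattern} and Corollary \ref{cor:divisors} are then deduced in Sections \ref{sec:thm1}, \ref{sec:thm2} and \ref{sec:cor}, respectively.

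\section{Lemmas and key proposition}\label{sec:lemmas}

We write $[n]=\{1,\ldots,n\}$, and $\operatorname{ord}_p$ for the $p$-adic valuation. Fix once and for all a sufficiently large integer $m$, and put
\begin{equation}\label{constants}
J=\lceil\log m\rceil,\qquad r=J^8,\qquad s=18m+12,\qquad H=5mJ,\qquad R=2r+H.
\end{equation}
By Mertens' theorem we may fix $w\geq4m$ such that
\begin{equation}\label{mertens}
\prod_{y_1\leq p<y_2}\Big(1-\frac{2m}{p}\Big)^{-1}\leq2\Big(\frac{\log y_2}{\log y_1}\Big)^{2m}\qquad(w\leq y_1<y_2).
\end{equation}
Let $W=2\prod_{p\leq w}p$, so that $4\mid W$. All of these are absolute constants, and implied constants may depend on them. We shall prove the theorems with
\begin{equation}\label{K0K1}
K_0=m(R+H)+J+1,\qquad K_1=2^{K_0}\big((2R+2H)!\big)^{m(R+H)}.
\end{equation}

We begin with the fundamental lemma of the sieve. As usual, $P(z)=\prod_{p<z}p$.

\begin{lemma}\label{lem:fundamental}
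Let $z\geq2$ and $X>0$, and let $\mathcal A$ be a finite sequence of integers. Suppose that for each $q\mid P(z)$ the number of terms divisible by $q$ is $g(q)X+r_q$, where $g$ is multiplicative, $g(p)=0$ for $p\leq w$, and $0\leq g(p)\leq2m/p$ for $p>w$. Then the number of terms coprime to $P(z)$ differs from $X\prod_{p<z}(1-g(p))$ by at most
\[
\frac{X}{10}\prod_{p<z}\big(1-g(p)\big)+\sum_{\substack{q\mid P(z)\\ q\leq z^s}}|r_q|.
\]
\end{lemma}

\begin{proof}
By \eqref{mertens}, we may apply \cite[Theorem 6.9]{FI} with dimension $\kappa=2m$, constant $K=2$ and level $z^s$. The relative error there is $e^{9\kappa-s}K^{10}=2^{10}e^{-12}<1/10$.
\end{proof}

The following form of the Bombieri--Vinogradov theorem is needed only for Theorem \ref{thm:pattern}. Let
\[
\Delta(y;q)=\max_{2\leq y'\leq y}\ \max_{(a,q)=1}\bigg|\pi(y';q,a)-\frac1{\varphi(q)}\int_2^{y'}\frac{du}{\log u}\bigg|.
\]

\begin{lemma}\label{lem:BV}
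For every $A>0$ and $y\geq2$ we have
\[
\sum_{q\leq y^{1/3}}(2m)^{\omega(q)}\Delta(y;q)\ll_A\frac{y}{(\log y)^A}.
\]
\end{lemma}

\begin{proof}
For the estimate without the factor $(2m)^{\omega(q)}$, see \cite[Chapter 28]{Da}. That factor is inserted by the Cauchy--Schwarz inequality, using $\Delta(y;q)\ll y/\varphi(q)$ and $\sum_{q\leq y}(2m)^{2\omega(q)}/\varphi(q)\ll(\log y)^{4m^2}$.
\end{proof}

Next we choose the guesses. The argument is the standard random construction that gives lower bounds for conflict colorings of graphs; compare \cite{DEKO}.

\begin{lemma}\label{lem:labels}
Let $\cJ_1,\ldots,\cJ_m\subset[m]$ each have at least $m/J^2$ elements. Then there are integers $e_{ij},e'_{ij}\in[r]$, for $i,j\in[m]$, with the following property. Whenever $U,U'\subset[m]$ satisfy
\begin{equation}\label{sizes}
|U|\geq\frac m{J^5},\qquad|U'|\geq m-\frac m{2J^2},
\end{equation}
and $f:U\to[r]$ and $f':U'\to[r]$ are any functions, there exist $i\in U$ and $j\in U'\cap\cJ_i$ such that $f(i)=e_{ij}$ and $f'(j)=e'_{ij}$.
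\end{lemma}

\begin{proof}
Choose all the $e_{ij}$ and $e'_{ij}$ independently and uniformly from $[r]$. For a given quadruple $(U,U',f,f')$, there are at least $m^2/(2J^7)$ pairs $(i,j)$ with $i\in U$ and $j\in U'\cap\cJ_i$. Each of them has the required property with probability $r^{-2}$, independently of the others. There are at most $(r+1)^{2m}$ quadruples. Hence the probability that the conclusion fails for some quadruple is at most
\[
(J^8+1)^{2m}\exp\Big(-\frac{m^2}{2J^{23}}\Big),
\]
which is less than $1$ because $m$ is large.
\end{proof}

We call a system of at most $2m$ linear forms $\alpha_\nu x+\beta_\nu\in\mathbb Z[x]$ \emph{admissible} if $(\alpha_\nu,\beta_\nu)=1$ for each $\nu$, and the $\alpha_\nu$ are nonzero and all have the same set of prime divisors, which includes every $p\leq w$. Given $N$, we set $\eta=1$ if $N$ is odd and $\eta=0$ if $N$ is even. Both theorems rest on the following construction.

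\begin{proposition}\label{mainprop}
There is an absolute constant $C_0$ such that, for all sufficiently large $N$, there are positive integers $D_{ij}\leq(\log N)^{C_0}$, for $i,j\in[m]$, and a set $\cP$ of at least $2m\log N$ primes not exceeding $(\log N)^2$, with the following properties.
\begin{enumerate}
\item The $D_{ij}$ are square-free, pairwise coprime and coprime to $2N$. No prime in $\cP$ divides $2N\prod_{i,j}D_{ij}$.
\item We have $\omega(D_{ij})\geq R$ for all $i,j$, and $\sum_{j}\big(\omega(D_{ij})-R\big)\leq H$ for each $i$.
\item For each prime $p\mid\prod_{i,j}D_{ij}$, let $\sigma_p,\tau_p$ be positive integers with $\min\{\sigma_p,\tau_p\}=1$. Let $F_1,\ldots,F_m,G_1,\ldots,G_m$ be pairwise coprime positive integers composed of primes in $\cP$. Put
\begin{equation}\label{AB}
A_i=2^\eta F_i\prod_{j=1}^m\prod_{p\mid D_{ij}}p^{\sigma_p},\qquad B_j=G_j\prod_{i=1}^m\prod_{p\mid D_{ij}}p^{\tau_p},
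\end{equation}
and let
\[
Q=W(A_1\cdots A_mB_1\cdots B_m)^2,\qquad T=\lfloor N/Q\rfloor-1.
\]
Suppose that $Q\leq N^{1/4}$. Then there is an admissible system $L_1,\ldots,L_m$, $L'_1,\ldots,L'_m$, whose leading coefficients divide $Q$ and whose values at integers are coprime to $Q$, such that
\begin{equation}\label{identity}
\frac{A_i}{D_{ij}}L_i(x)+\frac{B_j}{D_{ij}}L'_j(x)=N\qquad(i,j\in[m]).
\end{equation}
For $0\leq x\leq T$, all of these forms take values between $T$ and $2N(\log N)^{C_0}$.
\end{enumerate}
\end{proposition}

Note that $D_{ij}$ divides both $A_i$ and $B_j$. The proof of the proposition is deferred to Section \ref{sec:prop}.

\section{Prime factors on the sifted set}\label{sec:sieve}

Throughout this section $T$ is a large integer, and $(L_\nu)$ is an admissible system with
\begin{equation}\label{range}
2\leq L_\nu(x)\leq T^{3/2}\qquad(1\leq x\leq T).
\end{equation}
Put $z=T^{1/(10s)}$, and let $M$ be a positive integer such that
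\begin{equation}\label{omegaM}
\omega(M)\leq z^{1/2}.
\end{equation}
Let $\cS$ be the set of $x\in[T]$ for which every $L_\nu(x)$ is square-free and coprime to $MP(z)$. We write $\rho(q)$ for the number of roots of $\prod_\nu L_\nu$ modulo $q$. Then $\rho(p)=0$ if $p$ divides the leading coefficients, and $1\leq\rho(p)\leq2m$ otherwise. By \eqref{mertens},
\begin{equation}\label{V}
V:=\prod_{p<z}\Big(1-\frac{\rho(p)}p\Big)\gg(\log T)^{-2m}.
\end{equation}

\subsection{The mean number of prime factors}

It is classical that the sieve produces values of $\kappa$ linear forms with $O(\kappa\log\kappa)$ prime factors in total; see \cite[Chapter 10]{HR}. We need a version that is uniform in the coefficients.

\begin{lemma}\label{lem:mean}
If $T$ exceeds an absolute constant, then $\frac12TV\leq|\cS|\leq2TV$, and for each $\nu$ we have
\[
\frac1{|\cS|}\sum_{x\in\cS}\omega\big(L_\nu(x)\big)\leq5J.
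\]
\end{lemma}

\begin{proof}
Let $\cS_0\supset\cS$ be the set of $x\in[T]$ for which $\prod_\nu L_\nu(x)$ is coprime to $P(z)$. We apply Lemma \ref{lem:fundamental} with $X=T$ and $g(q)=\rho(q)/q$. Here $|r_q|\leq\rho(q)\leq q$ and $z^s=T^{1/10}$, so
\[
\big||\cS_0|-TV\big|\leq\tfrac1{10}TV+T^{1/5}.
\]
If $x\in\cS_0\setminus\cS$, then some $L_\nu(x)$ is divisible either by $p^2$ with $z\leq p\leq T^{3/4}$, or by a prime $p\geq z$ dividing $M$. Each such condition confines $x$ to at most one residue class, so by \eqref{omegaM},
\begin{equation}\label{removed}
|\cS_0\setminus\cS|\ll\sum_{z\leq p\leq T^{3/4}}\Big(\frac T{p^2}+1\Big)+\sum_{\substack{p\mid M\\p\geq z}}\Big(\frac Tp+1\Big)\ll Tz^{-1/2}.
\end{equation}
In view of \eqref{V}, the bounds for $|\cS|$ follow.

Now let $z\leq p\leq T^{1/2}$. The integers $x$ with $p\mid L_\nu(x)$, if there are any, form one residue class modulo $p$. Sifting this class in the same way, with $X=T/p$, we find that at most
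\[
\frac{11TV}{10p}+T^{1/5}\leq\frac{2TV}p\leq\frac{4|\cS|}p
\]
of them lie in $\cS$. By \eqref{range}, $L_\nu(x)$ has at most two prime factors exceeding $T^{1/2}$. The mean value of $\omega(L_\nu(x))$ on $\cS$ is therefore at most
\[
2+4\sum_{z\leq p\leq T^{1/2}}\frac1p\leq3+4\log(5s),
\]
and this is at most $5J$ because $m$ is large.
\end{proof}

\subsection{An exact number of prime factors}

The number of prime factors of any \emph{one} of the forms can be specified by means of the Bombieri--Vinogradov theorem, as in the work on small gaps between products of primes in \cite{GGPY1, Th}.

\begin{lemma}\label{lem:exact}
Let $A>0$ be fixed. Suppose in addition that the form $L_\nu(x)=\alpha x+\beta$ satisfies $|\alpha|\leq(\log T)^A$, and that $T\leq L_\nu(x)\leq T(\log T)^A$ for $0\leq x\leq T$. If $T$ is sufficiently large in terms of $A$, then
\[
\#\big\{x\in\cS:\omega\big(L_\nu(x)\big)=J\big\}\geq\frac{|\cS|}{J^4}.
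\]
\end{lemma}

\begin{proof}
Let $E$ be a product of $J-1$ distinct primes from $[z,T^{1/(2J)}]$. Then $E\leq T^{1/2}$, and $(E,\alpha)=1$ since $|\alpha|<z$. Consider those $x\in[T]$ for which $L_\nu(x)=E\varpi$ with $\varpi$ prime. For such $x$ we have $\varpi\geq T^{1/2}$. Hence $\omega(L_\nu(x))=J$, and $x$ determines $E$.

The primes $\varpi$ that occur are precisely those in a certain reduced class modulo $|\alpha|$ and in a certain interval $I_E\subset[T^{1/2},y]$ of length $|\alpha|T/E$, where $y=T(\log T)^A/E$. Put
\[
X=\frac1{\varphi(|\alpha|)}\int_{I_E}\frac{du}{\log u}\geq\frac{|\alpha|}{\varphi(|\alpha|)}\cdot\frac T{2E\log T}.
\]
We sift the values of $\prod_\mu L_\mu(x)$ at these $x$. Let $q\mid P(z)$. If $(q,\alpha)>1$, then none of the values is divisible by $q$. Suppose that $(q,\alpha)=1$. Since $E\varpi$ is coprime to $q$, divisibility by $q$ means that $x$ lies in one of the $\prod_{p\mid q}(\rho(p)-1)$ classes modulo $q$ on which $\prod_\mu L_\mu$ vanishes and $L_\nu$ is invertible. Each of these classes corresponds to one reduced class for $\varpi$ modulo $|\alpha|q$. We may thus use Lemma \ref{lem:fundamental} with
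\[
g(p)=\begin{cases}(\rho(p)-1)/(p-1)&\text{if }p\nmid\alpha,\\0&\text{if }p\mid\alpha,\end{cases}\qquad|r_q|\ll(2m)^{\omega(q)}\big(\Delta(y;|\alpha|q)+1\big).
\]
Note that $g(p)\leq\rho(p)/p\leq2m/p$. For $q\leq T^{1/10}$ we have $|\alpha|q\leq y^{1/3}$, so by Lemma \ref{lem:BV} the remainders contribute $O_A\big(TE^{-1}(\log T)^{-2m-1}\big)$.

For $p\nmid\alpha$ we have $1-g(p)=(1-\rho(p)/p)(1-1/p)^{-1}$. Consequently
\[
X\prod_{p<z}\big(1-g(p)\big)\geq\frac{TV}{2E\log T}\prod_{p<z}\Big(1-\frac1p\Big)^{-1}\geq\frac{TV\log z}{2E\log T}=\frac{TV}{20sE}.
\]
Recalling \eqref{V}, we see that at least $TV/(40sE)$ of the integers $x$ under consideration belong to $\cS_0$.

It remains to sum over $E$. Let $n=J-1$, so that $\log m-1\leq n<\log m$, and let $\Lambda=\log(5s/J)$. By Mertens' theorem, $\sum_E1/E=\Lambda^n/n!+o(1)$ as $T\to\infty$. We have $\Lambda\geq n-\log J$ and $n!\leq e\sqrt n\,(n/e)^n$. Since $m$ is large, it follows that
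\[
\frac{\Lambda^n}{n!}\geq\Big(1-\frac{\log J}n\Big)^n\frac{e^{n-1}}{\sqrt n}\geq\frac m{e^2J^{5/2}}\geq\frac{2m}{J^3}.
\]
After we discard the set in \eqref{removed}, there remain at least
\[
\frac{mTV}{50sJ^3}\geq\frac{m|\cS|}{100sJ^3}\geq\frac{|\cS|}{J^4}
\]
elements $x\in\cS$ with $\omega(L_\nu(x))=J$. The last inequality holds because $s\leq19m$ and $J$ is large.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{sec:prop}

\subsection{The integers $D_{ij}$}

We shall take
\[
D_{ij}=u_i+v_j,\qquad v_j=1+Wj,
\]
where $u_1,\ldots,u_m$ are positive multiples of $W$, chosen one at a time. Every $D_{ij}$ is then $1$ modulo $W$. The prime factors of $D_{ij}-D_{ij'}=W(j-j')$ are at most $w$ when $j\neq j'$, so the integers $D_{i1},\ldots,D_{im}$ are automatically pairwise coprime.

Suppose that $u_{i'}$ has been chosen for all $i'<i$, with each $D_{i'j}\leq(\log N)^{C_0}$, and let
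\[
M=N\prod_{i'<i}\prod_{j=1}^mD_{i'j}.
\]
Then $\omega(M)\leq2\log N$ for large $N$, so there are $mR$ distinct primes in $(w,(\log N)^2]$ that do not divide $M$. Split them into $m$ sets of size $R$, with products $P_1,\ldots,P_m$, and put $P=P_1\cdots P_m$. By the Chinese remainder theorem, there is an integer $0\leq y_0<P^2$ such that
\[
1+W(y_0+j)\equiv P_j\pmod{P_j^2}\qquad(j\in[m]).
\]
Consider the forms
\[
\widetilde L_j(x)=\frac{1+W(y_0+P^2x+j)}{P_j}\qquad(j\in[m]).
\]
They have integer coefficients, and each leading coefficient has the same prime divisors as $WP$. The values of $\widetilde L_j$ are coprime to $W$, and are congruent to $1$ modulo $P_j$. If $p\mid P_{j'}$ with $j'\neq j$, then $P_j\widetilde L_j(x)\equiv W(j-j')\not\equiv0\pmod p$. Hence the system is admissible.

We apply Lemma \ref{lem:mean} to this system with $T=\lceil(\log N)^{40s+10mR}\rceil$. Condition \eqref{range} holds because $P^2\leq(\log N)^{4mR}$, and \eqref{omegaM} holds because $z^{1/2}\geq(\log N)^2$. We obtain an $x\in[T]$ for which every $\widetilde L_j(x)$ is square-free and coprime to $M$, and
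\[
\sum_{j=1}^m\omega\big(\widetilde L_j(x)\big)\leq5mJ=H.
\]
Set $u_i=W(y_0+P^2x)$. Then $D_{ij}=P_j\widetilde L_j(x)$ is square-free and coprime to $M$, and $\omega(D_{ij})=R+\omega(\widetilde L_j(x))$. Also $D_{ij}\leq(\log N)^{C_0}$ with $C_0=40s+14mR+1$. This completes the inductive step.

The $u_i$ are distinct, since the $D_{i1}$ are pairwise coprime and exceed $1$. Let $\cP$ be the set of primes up to $(\log N)^2$ that do not divide
\[
NW\prod_{i,j}D_{ij}\prod_{i<i'}(u_i-u_{i'}).
\]
This integer has $O(\log N)$ prime divisors, so $|\cP|\geq2m\log N$ for large $N$. We have now established (1) and (2).

\subsection{The linear forms}

Let $A_i$, $B_j$ and $Q$ be as in (3). We claim that for every prime $p\mid Q$ there is an integer $n$ such that
\begin{equation}\label{valuations}
\operatorname{ord}_p(u_iN+n)=\operatorname{ord}_p(A_i),\qquad\operatorname{ord}_p(v_jN-n)=\operatorname{ord}_p(B_j)\qquad(i,j\in[m]).
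\end{equation}
We distinguish three cases, making repeated use of the identity
\begin{equation}\label{sum}
(u_iN+n)+(v_jN-n)=D_{ij}N.
\end{equation}

Suppose first that $p\leq w$. Modulo $W$ we have $u_iN+n\equiv n$ and $v_jN-n\equiv N-n$. If $p$ is odd, we take $n\not\equiv0,N\pmod p$. If $p=2$, we take $n\equiv2^\eta\pmod4$, and then $N-n$ is odd.

Suppose next that $p\mid D_{ij}$. Then $p$ is odd and $p\,\|\,D_{ij}N$. We choose $n$ as follows.
\begin{itemize}
\item If $\sigma_p\geq2$, we take $u_iN+n=p^{\sigma_p}$.
\item If $\tau_p\geq2$, we take $v_jN-n=p^{\tau_p}$.
\item If $\sigma_p=\tau_p=1$, we take $u_iN+n=ph$, where $h\not\equiv0,D_{ij}N/p\pmod p$.
\end{itemize}
In each case \eqref{sum} shows that $u_iN+n$ and $v_jN-n$ have valuations $\sigma_p$ and $\tau_p$, respectively. For $i'\neq i$ and $j'\neq j$, it also gives
\[
u_{i'}N+n\equiv D_{i'j}N\not\equiv0\pmod p,\qquad v_{j'}N-n\equiv D_{ij'}N\not\equiv0\pmod p,
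\]
as \eqref{valuations} requires.

Finally, suppose that $p\in\cP$. If $p^h\,\|\,F_i$ with $h\geq1$, we take $u_iN+n=p^h$. Modulo $p$, each of the other $2m-1$ numbers in \eqref{valuations} is then congruent to some $(u_{i'}-u_i)N$ or $D_{ij}N$, and these are nonzero by the definition of $\cP$. If $p^h\,\|\,G_j$, we take $v_jN-n=p^h$ and argue in the same way, noting that $p\nmid v_{j'}-v_j$ for $j'\neq j$. This proves the claim.

For each $p\mid Q$, the valuation $\operatorname{ord}_p(Q)$ is strictly larger than every $\operatorname{ord}_p(A_i)$ and every $\operatorname{ord}_p(B_j)$. So \eqref{valuations} depends only on $n$ modulo $p^{\operatorname{ord}_p(Q)}$, and there is a single integer $0\leq n_0<Q$ that satisfies it for all $p\mid Q$. Define
\[
L_i(x)=\frac{u_iN+n_0+Qx}{A_i},\qquad L'_j(x)=\frac{v_jN-n_0-Qx}{B_j}.
\]
The leading coefficients of these forms have the same prime divisors as $Q$, and their constant terms are integers coprime to $Q$. Hence the system is admissible, and all its values are coprime to $Q$. The identity \eqref{identity} follows from \eqref{sum}.

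For $0\leq x\leq T$ we have $0\leq n_0+Qx\leq N$. Since $u_i\geq1$ and $v_j\geq2$, the numerators above lie between $N$ and $2N(\log N)^{C_0}$. The denominators lie between $1$ and $Q$, which gives the last assertion of the proposition. \qed

\section{Proof of Theorem \ref{thm:uniform} using Proposition \ref{mainprop}}\label{sec:thm1}

Let $D_{ij}$ and $\cP$ be given by Proposition \ref{mainprop}, so that
\begin{equation}\label{omegaD}
R\leq\omega(D_{ij})\leq R+H.
\end{equation}
Let $e_{ij}$ and $e'_{ij}$ be given by Lemma \ref{lem:labels}, with $\cJ_i=[m]$ for every $i$.

The two numbers $R-r+e_{ij}$ and $R-r+e'_{ij}$ are at most $R$, and their sum exceeds $2(R-r)=R+H$. By \eqref{omegaD}, the set of primes dividing $D_{ij}$ is therefore the union of two subsets having these respective sizes. We put $\sigma_p=1$ on the first subset and $\sigma_p=2$ off it, and we put $\tau_p=1$ on the second subset and $\tau_p=2$ off it. Then $\min\{\sigma_p,\tau_p\}=1$ for every $p\mid D_{ij}$.

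Apart from the factors $F_i$ and $G_j$, each of the integers in \eqref{AB} has at most $m(R+H)+1\leq K_0$ prime divisors. We may assume that $k+R$ and $\ell+R$ are at most $\log N$. Hence we can choose pairwise coprime square-free integers $F_i$ and $G_j$, composed of primes in $\cP$, such that
\[
\omega(A_i)=k+R-r,\qquad\omega(B_j)=\ell+R-r.
\]
Division by $D_{ij}$ removes from $A_i$ exactly those primes $p\mid D_{ij}$ with $\sigma_p=1$, and similarly for $B_j$. Thus, for all $i$ and $j$,
\begin{equation}\label{tuned}
\omega\Big(\frac{A_i}{D_{ij}}\Big)=k-e_{ij},\qquad\omega\Big(\frac{B_j}{D_{ij}}\Big)=\ell-e'_{ij}.
\end{equation}
Moreover, $Q\leq(\log N)^{C_1(k+\ell)}$ for an absolute constant $C_1\geq1$. Taking $c=1/(8C_1)$ ensures that $Q\leq N^{1/4}$.

Proposition \ref{mainprop} now provides the forms $L_i$ and $L'_j$. Since $T\gg N^{3/4}$, they satisfy \eqref{range}, and \eqref{omegaM} holds with $M=N$. Let $\cS$ be the corresponding sifted set. By Lemma \ref{lem:mean} and Markov's inequality, at least half of the $x\in\cS$ satisfy
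\[
\sum_{i=1}^m\omega\big(L_i(x)\big)+\sum_{j=1}^m\omega\big(L'_j(x)\big)\leq20mJ.
\]
Fix such an $x$, and put
\[
U=\big\{i:\omega\big(L_i(x)\big)\leq r\big\},\qquad U'=\big\{j:\omega\big(L'_j(x)\big)\leq r\big\}.
\]
Each of these sets omits at most $20m/J^7$ elements of $[m]$, so \eqref{sizes} holds. All the values of the forms exceed $1$, so Lemma \ref{lem:labels} gives a pair $(i,j)$ with
\[
\omega\big(L_i(x)\big)=e_{ij},\qquad\omega\big(L'_j(x)\big)=e'_{ij}.
\]
For this pair, let
\begin{equation}\label{ab}
a=\frac{A_i}{D_{ij}}L_i(x),\qquad b=\frac{B_j}{D_{ij}}L'_j(x).
\end{equation}
These are positive integers, and $a+b=N$ by \eqref{identity}. The values of the forms are square-free and coprime to $Q$, so $a$ and $b$ are cube-free, and \eqref{tuned} gives $\omega(a)=k$ and $\omega(b)=\ell$. Both $A_i$ and $L_i(x)$ are coprime to $N$, whence $(a,b)=(a,N)=1$.

For each pair $(i,j)$, the integer $a$ determines $x$. By Lemma \ref{lem:mean} and \eqref{V}, the number of distinct solutions is therefore at least
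\[
\frac{|\cS|}{2m^2}\gg\frac N{Q(\log N)^{2m}}.
\]
This gives the stated lower bound for a suitable $C$. We have not used Lemma \ref{lem:BV}, and all the constants are effective. \qed

\section{Proof of Theorem \ref{thm:pattern}}\label{sec:thm2}

We again take $D_{ij}$ and $\cP$ from Proposition \ref{mainprop}. This time we set $\sigma_p=1$ for every $p$, so that the $\tau_p$ may be arbitrary positive integers.

By part (2) of the proposition, for each $i$ there are at least $m/2$ indices $j$ with $R\leq\omega(D_{ij})\leq R+10J$. Hence there is a set $\cJ_i\subset[m]$, with
\[
|\cJ_i|\geq\frac m{2(10J+1)}\geq\frac m{J^2},
\]
on which $j\mapsto\omega(D_{ij})$ is constant. We apply Lemma \ref{lem:labels} to these sets, and we shall use only the integers $e'_{ij}$.

For $j\in\cJ_i$, the integer $2^\eta\prod_{j'\neq j}D_{ij'}$ is square-free. The number of its prime factors does not depend on $j$, and is at most $m(R+H)+1=K_0-J$. Since $1$ occurs at least $K_0$ times in $\mathbf k$, we can choose $F_i$ so that the following holds:
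\begin{equation}\label{leftpattern}
\text{for $j\in\cJ_i$, the exponent pattern of $A_i/D_{ij}$ is $\mathbf k$ with $J$ ones deleted.}
\end{equation}
Only boundedly many primes of $\cP$ are needed here and below, so the $F_i$ and $G_j$ can be taken pairwise coprime.

For part (1) of the theorem, put $\tau_p=1$ for exactly $e'_{ij}$ of the primes dividing $D_{ij}$, and $\tau_p=2$ for the rest. This is possible as $e'_{ij}\leq r\leq\omega(D_{ij})$. Since $\ell\geq K_0$, we can choose $G_j$ with $\omega(B_j)=\ell$. Then
\begin{equation}\label{rightomega}
\omega\Big(\frac{B_j}{D_{ij}}\Big)=\ell-e'_{ij}.
\end{equation}

For part (2), put $\tau_p=1$ for $e'_{ij}-1$ of the primes dividing $D_{ij}$. There remain $h=\omega(D_{ij})-e'_{ij}+1\geq1$ primes, to which we assign the exponents $h,h+1,\ldots,2h-1$. Then
\[
\prod_{p\mid D_{ij}}\frac{\tau_p}{\tau_p+1}=2^{1-e'_{ij}}\cdot\frac h{h+1}\cdots\frac{2h-1}{2h}=2^{-e'_{ij}}.
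\]
The number $t_j=\prod_i\prod_{p\mid D_{ij}}(\tau_p+1)$ is a product of at most $m(R+H)$ positive integers, none of which exceeds $2R+2H$. By \eqref{K0K1} it divides $K_1$, and hence it divides $t$. We take $G_j$ to be the $(t/t_j-1)$-th power of a prime in $\cP$. Then $d(B_j)=t$, and
\begin{equation}\label{rightd}
d\Big(\frac{B_j}{D_{ij}}\Big)=d(B_j)\prod_{p\mid D_{ij}}\frac{\tau_p}{\tau_p+1}=2^{-e'_{ij}}t.
\end{equation}

In either part, $Q$ is at most a fixed power of $\log N$, the exponent depending on $\mathbf k$, $\ell$ and $t$. For large $N$, the forms given by Proposition \ref{mainprop} therefore satisfy the hypotheses of Lemmas \ref{lem:mean} and \ref{lem:exact}, with $M=N$. For $x\in\cS$, let
\[
U(x)=\big\{i:\omega\big(L_i(x)\big)=J\big\},\qquad Z(x)=\sum_{j=1}^m\omega\big(L'_j(x)\big).
\]
By Lemma \ref{lem:exact}, the mean value of $|U(x)|$ on $\cS$ is at least $m/J^4$. As $|U(x)|\leq m$, we have $|U(x)|\geq m/(2J^4)$ for a proportion at least $1/(2J^4)$ of the $x\in\cS$. By Lemma \ref{lem:mean}, we have $Z(x)>20mJ^5$ for a proportion at most $1/(4J^4)$. Hence at least $|\cS|/(4J^4)$ elements of $\cS$ satisfy both
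\[
|U(x)|\geq\frac m{2J^4}\qquad\text{and}\qquad Z(x)\leq20mJ^5.
\]

Fix such an $x$. The set $U'=\{j:\omega(L'_j(x))\leq r\}$ omits at most $20m/J^3$ elements of $[m]$, so \eqref{sizes} holds for $U=U(x)$ and $U'$. Lemma \ref{lem:labels}, applied with $f=1$ and $f'(j)=\omega(L'_j(x))$, gives $i\in U(x)$ and $j\in\cJ_i$ with $\omega(L'_j(x))=e'_{ij}$. Define $a$ and $b$ by \eqref{ab}. As before, they are coprime positive integers with sum $N$.

The integer $L_i(x)$ is a product of $J$ distinct primes not dividing $Q$, so $a$ has exponent pattern $\mathbf k$ by \eqref{leftpattern}. The integer $L'_j(x)$ is a product of $e'_{ij}$ distinct primes not dividing $Q$. Thus $\omega(b)=\ell$ in part (1), by \eqref{rightomega}, and $d(b)=t$ in part (2), by \eqref{rightd}. The number of distinct representations obtained is at least
\[
\frac{|\cS|}{4J^4m^2}\gg\frac N{Q(\log N)^{2m}},
\]
and the theorem follows. \qed

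\section{Proof of Corollary \ref{cor:divisors}}\label{sec:cor}

By \eqref{K0K1}, we can write $t_1=2^{K_0}h$ with $h\in\mathbb N$. Let $\mathbf k$ consist of $K_0$ ones, together with the exponent $h-1$ if $h>1$. Every integer with this exponent pattern has exactly $t_1$ divisors. Part (2) of Theorem \ref{thm:pattern}, with $t=t_2$, now gives the first assertion. The second is the case $t_1=t_2=K_1$. For the third, write $\xi=h_1/h_2$ with $h_1,h_2\in\mathbb N$, and take $t_1=h_1K_1$ and $t_2=h_2K_1$. \qed

\end{document}
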